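\documentclass[10pt]{amsart}
\usepackage{amsthm,amscd,amssymb,amsmath}

\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\def\Q{\mathbf Q}\def\C{\mathbf C}\def\R{\mathbf R}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cM{\mathcal M}
\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\cV{\mathcal V}\def\cW{\mathcal W}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\tJ{\widetilde{\mathcal J}}\def\tM{\widetilde{\mathcal M}}
\def\m{\mathfrak m}\def\fa{\mathfrak a}\def\fb{\mathfrak b}
\def\phi{\varphi}
\def\GL{\mathrm{GL}}\def\PGL{\mathrm{PGL}}\def\ord{\mathrm{ord}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
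\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\cone}{cone}

\title{Stable cohomology of spaces of surfaces with many triple points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Mumford's conjecture for algebraic surfaces. Consider non-singular surfaces with a finite birational map onto a surface of large degree in $\mathbf P^3$, with many triple points and a sufficiently positive arithmetically Cohen--Macaulay double curve. The rational cohomology of their moduli spaces stabilizes to the polynomial algebra on the generalized Miller--Morita--Mumford classes.
\end{abstract}
\maketitle

\section{Introduction}

Consider a family $\pi\colon X\to S$ of non-singular complex projective surfaces with a morphism $X\to\mathbf P^3$. The Chern classes of the relative tangent bundle and the hyperplane class $h$ give the generalized Miller--Morita--Mumford classes
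$$\kappa_{i,j,l}=\pi_*(c_1^ic_2^jh^l)\in H^{2(i+2j+l-2)}(S;\Q).$$
For curves, the analogous classes freely generate the stable cohomology of the moduli space. This is Mumford's conjecture, proved by Madsen and Weiss \cite{MW} and extended to curves with a continuous map to a fixed space by Cohen and Madsen \cite{CM}. Galatius and Randal-Williams \cite{GRW} proved a version for differentiable manifolds of higher dimension. In this paper we prove a version for algebraic surfaces: on the moduli spaces of finite maps to $\mathbf P^3$ described in section~\ref{result}, the $\kappa_{i,j,l}$ freely generate the cohomology in a range of degrees that tends to infinity. The stable cohomology is thus that of a component of the infinite loop space $\Omega^\infty(MTU(2)\wedge\mathbf P^3_+)$ of \cite{GMTW}.

The best understood moduli spaces of higher-dimensional varieties behave quite differently. Tommasi \cite{Tom} showed that the moduli space of non-singular hypersurfaces of degree $d$ has no rational cohomology in degree $0<k<\frac{d+1}2$, so that all $\kappa$-classes vanish there. Aumonier \cite{Aum1,Aum2} explained this by an $h$-principle, which identifies the stable homology of spaces of smooth divisors with that of spaces of continuous sections. Ebert \cite{Ebe} proved that the $\kappa$-classes are independent if one considers all holomorphic fibre bundles at once. To our knowledge, no sequence of connected moduli spaces of projective varieties of dimension greater than one was known to have the stable cohomology predicted by the Madsen--Weiss theorem. Our result says that this cohomology appears once the surfaces in $\mathbf P^3$ are allowed to cross themselves often enough.

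The proof treats the triple points as particles. Away from them, a surface is described by linear data: a Hilbert--Burch matrix for its double curve and a quadratic form. If all triple points are ordinary, they form a configuration space, to which McDuff's theorem \cite{McD} applies. Vassiliev's method \cite{Vas} is then used twice. As in \cite{Tom,Aum1}, it removes the singular surfaces. Before that, we run it in the opposite direction, by induction on the homological degree, to add the surfaces whose triple points have collided. This reduces the problem to the cohomology of a stack of germs of finite maps, which we compute directly.

Several ingredients come from other settings. The algebra of finite birational maps is due to Catanese \cite{Cat}, Mond and Pellikaan \cite{MP}, and de Jong and van Straten \cite{dJvS}. The stack of finite derived schemes that we use appears in \cite{EHKSY}. Proposition~\ref{local} is an algebraic counterpart of the description of classifying spaces of multisingularities by Kazarian \cite{Kaz} and Sz\H ucs \cite{Szu}. For curves, Bianchi \cite{Bia} recovers the Madsen--Weiss theorem from colliding branch points; see also \cite{DP}.

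\subsection*{Notation}
Homology and cohomology have rational coefficients. A map of spaces, of pairs or of chain complexes is \emph{$i$-acyclic} if its cone has no homology in degree $\le i$. Such a map is an isomorphism on cohomology in degree $<i$.

A \emph{stack} is a higher Artin stack locally of finite type over $\C$ \cite{TV}, and a \emph{chart} is a smooth morphism to it from a scheme. The homotopy type of a smooth stack, or of any sheaf on smooth schemes or complex manifolds, is the homotopy colimit of the manifolds mapping to it. For a stack $\cY$ over $P=\mathbf P^3$, we write $\cY_p$ for its fibre at $p$ and $\Gamma(\cY)$ for the space of sections of the associated fibration.

\section{The result}\label{result}

Let $\phi\colon X\to P$ be a finite morphism from a non-singular projective surface, birational onto its image. The Fitting ideal $\Fit_i$ of $\phi_*\cO_X$ vanishes where the fibre has length greater than $i$. Thus $\Fit_0$ defines the image, $\Fit_1$ the \emph{double curve} $Z$, and $\Fit_2$ the \emph{triple scheme}. If the image has ordinary singularities, the triple scheme is its set of triple points.

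Fix integers $u_1,\dots,u_r$ and $v_0,\dots,v_r$ with $\sum u_i=\sum v_j$ and
$$e:=\min u_i-\max v_j>0.$$
We denote by $\cM=\cM_{d,T}(u,v)$ the moduli space of maps $\phi$ whose image has degree $d$, whose triple scheme is finite of length $T$, and whose double curve has a resolution
\begin{equation}\label{HB}
0\to\bigoplus\cO(-u_i)\to\bigoplus\cO(-v_j)\to I_Z\to0.
\end{equation}

\begin{thm}
For every $k\ge0$ there are numbers $r_0(k)$, $T_0(k,r)$ and $e_0(k,r,T)$ with the following property. Assume that
\begin{enumerate}
\item[(a)] the $u_i$ and $v_j$ together take exactly four values, each at least $r_0$ times;
\item[(b)] $T\ge T_0$, $e\ge e_0$ and $d\ge2\max u_i$.
\end{enumerate}
Then $\cM$ is smooth, non-empty and connected, and the homomorphism
$$\Q\bigl[\kappa_{i,j,l}\ \big|\ i,j\ge0,\ 0\le l\le3,\ i+2j+l\ge3\bigr]\longrightarrow H^\bullet(\cM;\Q)$$
is an isomorphism in degree $\le k$.
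\end{thm}

In particular, the Betti numbers of $\cM$ stabilize, with Poincar\'e series
$$\prod_{m\ge1}(1-x^{2m})^{-(2m+4)}.$$
To satisfy the hypotheses, take $a\ge r_0$, a large integer $b$, and $t=(2a+1)b+1$. Let $u$ consist of $a$ copies each of $t$ and $t-1$, and let $v$ consist of $a$ copies of $t-b$ and $a+1$ copies of $t-b-1$.

\begin{cor}
Under the same hypotheses, $[\cM/\PGL_4]$ is an open substack of the moduli stack of polarized surfaces, and its surfaces have ample canonical bundle. In degree $\le k$ its cohomology is freely generated by the $\kappa_{i,j,l}$ and the three generators of $H^\bullet(B\PGL_4)$. Hence for every $k$ there is a connected component of the moduli stack of canonically polarized surfaces on which the classes $\pi_*(c_1^ic_2^j)$, $i+2j\ge3$, satisfy no relation of degree $\le k$.
\end{cor}

We do not compute the constants, and we do not claim that $[\cM/\PGL_4]$ is a whole component of the moduli stack. Dimension two enters the proof because it makes the triple points isolated.

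\medskip
To compare $\cM$ with a space of sections, let $\cA$ be the stack of finite quasi-smooth derived schemes $F\to S$ of virtual relative dimension $-1$. Locally, $F$ is the derived zero locus of $m+1$ functions on an open subset of $\mathbf A^m_S$. By the length of a fibre we mean that of the underlying scheme. We check in Lemma~\ref{stack} that $\cA$ is smooth.

A finite morphism from a non-singular surface to $P$ is the same as a map $P\to\cA$ whose total space is non-singular. This is a condition on $1$-jets. Let $\cJ\to P$ be the stack of $N$-jets satisfying it; its homotopy type does not depend on $N\ge1$. The universal fibre $\pi\colon\cF\to\cJ$ carries the rank two bundle of tangent planes to the total space.

\begin{prop}\label{local}
The stack $\cJ_p$ is simply connected, and $H^\bullet(\cJ_p)$ is the polynomial algebra on the classes $\pi_*(c_1^ic_2^j)$, $i,j\ge0$, of degree $2i+4j+2$. The codimension in $\cJ_p$ of the locus where the fibre has length $>\ell$ tends to infinity with $\ell$.
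\end{prop}

For $F\in\cA(S)$, let $E_F$ be the dual of the fibre of $\cO_S\to\cO_F$. It is a perfect complex of rank $1$ and amplitude $[-1,0]$, with a canonical section. For $\phi\in\cM$ it is the sheaf $I_Z(d)$, by the Hilbert--Burch theorem, and the section is the equation of the image. Put
$$A=\bigoplus\cO(d-u_i),\qquad B=\bigoplus\cO(d-v_j),\qquad G=\Aut A\times\Aut B.$$
Let $\cX\to P$ be the stack of triples consisting of a matrix $M\colon A_p\to B_p$, a point $F$ of $\cA$ and an isomorphism $\cone(M)\cong E_F$. It is smooth over $\cA\times P$: one chooses a map $B_p\to E_F$ that is surjective on $H^0$, and then identifies its fibre with $A_p$. Let $\tJ$ be the stack of $N$-jets of sections of $\cX$ that lie over $\cJ$.

Let $\tM$ be the space of maps $\phi\in\cM$ with a chosen resolution \eqref{HB}. Since $H^1(I_Z(m))=0$ for all $m$ and $A$ is rigid, such a resolution extends to every small deformation of $\phi$. Since $\Hom(B,A)=\Ext^1(B,A)=0$, the map $\tM\to\cM$ is a $G$-torsor. Most of the paper is devoted to the following statement.

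\begin{lem}\label{main}
If {\rm(b)} holds, then $\tM$ is smooth, and taking jets gives a $(k+1)$-acyclic map from $\tM$ to one connected component of $\Gamma(\tJ)$.
\end{lem}

\begin{proof}[Proof of the Theorem]
The $K$-theory classes of $E_F$ and of $B-A$ give a commutative square
$$\begin{CD}
\Gamma(\tJ)/\!\!/G@>>>\Gamma(\cJ)\\
@VVV@VVV\\
BG@>>>\Map(P,BU),
\end{CD}$$
where $/\!\!/$ is the homotopy quotient. If $F$ has length at most $\ell$, the non-surjective maps $B_p\to H^0(E_F)$ have codimension at least $r+2-\ell$. The map $B\GL_r\to BU$ is $2r$-connected. By the last part of Proposition~\ref{local}, the map from $\tJ_p$ to the homotopy fibre of $\cJ_p\to BU$ is therefore as highly connected as we wish once $r_0$ is large. The same then holds for the map between the vertical homotopy fibres of the square.

The group $G$ has the homotopy type of a product of four unitary groups of rank $\ge r_0$, one for each twist $\cO(t_1),\dots,\cO(t_4)$ occurring in $A\oplus B$. Both $BG$ and the components of $\Map(P,BU)$ are simply connected, with rational homotopy in even degrees only. On $\pi_{2m}\otimes\Q$, for $1\le m\le r_0$, the lower arrow is
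$$\Q^4\to H^\bullet(P),\qquad(x_i)\mapsto\sum\pm x_i\exp(t_ih),$$
which is invertible by Vandermonde's determinant. Together with Lemma~\ref{main}, this shows that $\cM\simeq\tM/\!\!/G$ has the cohomology of a component of $\Gamma(\cJ)$ in degree $\le k$.

By Proposition~\ref{local}, the classes $\pi_*(c_1^ic_2^j)$ define a fibrewise rationalization
$$\cJ\to P\times\prod_{i,j\ge0}K(\Q,2i+4j+2).$$
It induces a rationalization on each component of the space of sections \cite[Thm.~5.3]{Mol}. By Thom's description of spaces of maps to Eilenberg--Mac Lane spaces, the cohomology of such a component is freely generated by the classes $\int_Ph^l\pi_*(c_1^ic_2^j)$ of positive degree. These pull back to the $\kappa_{i,j,l}$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Dualizing the resolution of $I_Z(d)$ gives
$$0\to B^\vee\to\cO\oplus A^\vee\to\phi_*\cO_X\to0.$$
The summands of $A$ and $B$ have large degree. Hence $h^0(\cO_X)=1$, $h^0(\phi^*\cO(1))=4$ and $h^1(\phi^*\cO(1))=0$. Moreover $\omega_X$ is a quotient of $\phi^*B(-4)$, so it is ample. Thus $\phi$ is given by a complete linear system, which deforms with the polarized surface. The conditions defining $\cM$ are open, and the first claim follows. The $\kappa$-classes descend to the quotient because $h=c_1(T_P)/4$, so the Leray--Hirsch theorem gives its cohomology. For the last claim, pull back a relation to $\cM$.
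\end{proof}

Proposition~\ref{local} is proved in section~\ref{germs}. In section~\ref{prescribed} we enlarge $\tM$ to a space in which jets can be prescribed freely, and in section~\ref{simplicial} we set up the form of Vassiliev's method that we need. Section~\ref{proof} combines the two to prove Lemma~\ref{main}.

\section{Germs of finite maps}\label{germs}

\begin{lem}\label{stack}
The stack $\cA$ is smooth, and so is the stack of $s$ distinct points in its universal family. For $l\le4$, the fibres of length $\ge l$ occur in codimension $l$. Outside codimension $4$, a fibre of length $\ge3$ consists of three reduced points. The complement of $\cJ_p$ in the stack of all jets has codimension $\ge4$.
\end{lem}
\begin{proof}
Let $W$ be the space of $(m+1)$-tuples of polynomials of degree $\le\delta$ in $m$ variables. Let $U\to W$ be the \'etale algebraic space of finite open and closed subschemes of their zero loci. Derived zero loci define $U\to\cA$, and every point of $\cA$ arises in this way for some $m$ and all large $\delta$.

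Maps from a given $F$ to such a zero locus are cut out in the linear stack of the perfect complex $\cO_F^m$, so the diagonal of $\cA$ is representable. The tangent complex of $\cA$ at $F$ is the cone of the Jacobian $\cO_F^m\to\cO_F^{m+1}$. It lies in degrees $\le0$, and $W$ maps onto its $H^0$ if $\delta$ is at least the length of $F$. There $U$ is a chart, and it is smooth.

The remaining claims can be checked on these charts with $\delta$ large. Containing a given subscheme of length $l$ imposes $l(m+1)$ independent linear conditions on $W$. For $l\le4$, the Hilbert scheme of $l$ points in $\mathbf A^m$ is irreducible of dimension $lm$. Finally, a singular point of the total space is a point of the fibre at which an $(m+1)\times(m+3)$ Jacobian matrix drops rank. This has codimension $1+3$.
\end{proof}

The next three statements hold for general reasons.

\begin{lem}\label{contract}
Let $\cY\to P$ be a smooth morphism of stacks. The map from formal germs of sections at $p$ to $N$-jets is a homotopy equivalence, and remains one after base change to any smooth stack. The same holds for holomorphic germs.
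\end{lem}
\begin{proof}
We may work locally on a manifold parametrizing a family of jets. If $\cY$ is a scheme, then in local coordinates the germs with these jets form a torsor under a sheaf of vector spaces, which scaling contracts. In general, lift the jets to a chart $U$. Germs in $U$ with the lifted jets surject locally onto germs in $\cY$ with the given jets. The \v Cech nerve of this surjection consists of germs with prescribed jets in $U\times_\cY\dots\times_\cY U$. We conclude by induction on the level of the higher stack $\cY$.
\end{proof}

\begin{lem}\label{fibrewise}
Let $\rho\colon\cY\to\cW$ be a smooth morphism of smooth stacks, $E$ a fibration over the homotopy type of $\cW$, and $\cY\to E$ a map over $\cW$. Let $\Sigma'\subset\Sigma\subset\cW$ be closed, of codimension $\ge a'$ and $\ge a$ respectively. If $\cY_w\to E_w$ is $i$-acyclic for all $w\in\Sigma\setminus\Sigma'$, then
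$$(\cY,\cY|_{\cW\setminus\Sigma})\to(E,E|_{\cW\setminus\Sigma})$$
is $\min(i+2a,2a'-1)$-acyclic.
\end{lem}
\begin{proof}
Homotopy colimits preserve acyclicity, so we may assume that $\cW$ is a manifold, of dimension $m$. As $\rho$ is smooth, $\rho_!\rho^!\Q$ has stalks $C_\bullet(\cY_w)$. It maps to the locally constant complex with stalks $C_\bullet(E_w)$; let $\mathcal D$ be the cone. By Poincar\'e duality, the $l$th homology of the cone of the map of pairs is $H_c^{2m-l}(\Sigma;\mathcal D)$. Now $\mathcal D$ lies in degrees $\le-i-1$ on $\Sigma\setminus\Sigma'$ and in degrees $\le0$ on $\Sigma'$. The claim follows because compactly supported cohomology vanishes above the real dimension.
\end{proof}

\begin{rem}[Tougeron's argument]\label{tougeron}
Let $\Sigma_N$ be closed subsets of the spaces of $N$-jets of maps to a smooth variety, each contained in the preimage of the previous one. If their codimensions are bounded, they are eventually constant. Then the preimages of some irreducible component lie in all later $\Sigma_N$. Hence the codimensions tend to infinity provided that every jet has an extension which eventually leaves the $\Sigma_N$.
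\end{rem}

\begin{proof}[Proof of Proposition~\ref{local}]
The locus where the fibre is empty is a point, and it is open and dense in the smooth stack $\cJ_p$. So $\cJ_p$ is simply connected. Disjoint union makes it an $H$-space.

Let $\cF_s$ be the stack of jets in $\cJ_p$ with $s$ distinct ordered points in the fibre. We claim that
\begin{equation}\label{marked}
\cF_s\to\cJ_p\times(B\GL_2)^s
\end{equation}
is a homology equivalence. Let $\cW\simeq B\GL_2$ be the quotient of the vector space of $N$-jets of maps $\phi\colon(\C^2,0)\to(P,p)$ by coordinate changes in the source. The map $\cF_s\to\cW^s$ is smooth, as one sees by extending jets to formal germs.

Call a jet in $\cW$ sufficient if $\phi^*\m_p$ generates an ideal containing $\m_0^N$. By Remark~\ref{tougeron}, the other jets have codimension tending to infinity with $N$. As $\cF_s$ has relative dimension $-s$ over $\cJ_p$, this proves the last assertion of the proposition.

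In a family with a fixed sufficient jet at a marked point, that point is open and closed in the fibre. So a fibre of $\cF_s\to\cW^s$ over sufficient jets is the product of $\cJ_p$, for the unmarked branches, with one factor for each marked branch. By Lemma~\ref{contract}, such a factor has the homotopy type of an affine space of power series modulo a pro-unipotent group, so it is contractible. The map from this fibre to $\cJ_p$ is thus a translation in a connected $H$-space, hence an equivalence. Lemma~\ref{fibrewise} with $N\to\infty$ proves the claim.

Let $\iota$ be the inclusion of the open point. As $\pi\colon\cF_1\to\cJ_p$ is finite, there is an exact Koszul complex
$$0\to\iota_!\Q\to\Q\to\pi_*\Q\to\Lambda^2\pi_*\Q\to\cdots.$$
Its $s$th exterior power is the alternating part of the direct image with compact supports from $\cF_s$. Apply $R\Hom(-,\Q)$ and put $V=H^{\bullet-2}(B\GL_2)$. By \eqref{marked} we obtain a spectral sequence
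$$E_1^{-s,\bullet}=H^\bullet(\cJ_p)\otimes\Lambda^sV\Longrightarrow\Q.$$
An element of $V$ gives a Gysin morphism from $\pi_*\Q$ to a shift of $\Q$, and $\Lambda^sV$ is spanned by exterior products of these. Thus $d_1$ is the Koszul differential of $\pi_*\colon V\to H^\bullet(\cJ_p)$, and
$$E_2^{-s,\bullet}=\operatorname{Tor}_s^{\Sym V}(H^\bullet(\cJ_p),\Q).$$

Suppose that $\operatorname{Tor}_1\neq0$, and let $m$ be its lowest degree. A class of that degree can only be killed by a class of degree $m+s-1$ in $\operatorname{Tor}_{1+s}$, for some $s\ge2$. But a minimal resolution shows that $\operatorname{Tor}_{1+s}$ starts in degree $\ge m+2s$. Hence $\operatorname{Tor}_1=0$ and $H^\bullet(\cJ_p)$ is free over $\Sym V$. The abutment shows that its rank is one.
\end{proof}

\section{Surfaces with prescribed jets}\label{prescribed}

From now on we put $n=k+1$ and assume $d\ge2\max u_i$.

We recall the \emph{rank condition} \cite{Cat,MP,dJvS}; see also \cite[Lemma~2.5]{KU}. Let $M$ be an $(r+1)\times r$ matrix over a Noetherian ring, whose ideal $I$ of maximal minors has grade $\ge2$. Let $\alpha$ be a column such that $f=\det(\alpha|M)$ is not a zero divisor. The cokernel of the transpose of $(\alpha|M)$ is an algebra, with the first generator as unit, if and only if all $r\times r$ minors of $(\alpha|M)$ lie in $I$. The algebra structure is then unique.

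A point of $\cX$ with values in a scheme locally gives such a presentation of $\cO_F$, with $\alpha$ a lift of the canonical section of $E_F$. Call the point \emph{regular} if $I$ and $f$ are as above. Regular points have no automorphisms. They are just the pairs $(M,f)$ that satisfy the rank condition and whose algebra is a local complete intersection over the base. By Lemma~\ref{stack} all charts of $\cX$ are regular, so morphisms out of $\cX$ can be defined in terms of such pairs.

The stack $\cX$ is quasi-compact, since its fibres $F$ have length $\le r+1$. The \emph{triple locus} $V(\Fit_2)\subset\cX$ has codimension $3$, and is therefore Cohen--Macaulay by \cite[Thm.~4.3]{MP}. Hence finite triple schemes vary in flat families, and their length is the intersection number with the triple locus.

Let $H$ be the total space of $\cH om(A,B)$, and let $\cV\to H$ be the vector bundle stack of the complex
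$$S_M=\Sym^2(\cone M)(-d)=[\Lambda^2A\to A\otimes B\to\Sym^2B](-d).$$
Its points are pairs $(M,q)$. Evaluating $q$ on the maximal minors of $M$ gives an element $f\in I^2(d)$. The fibres of $\cV\to P$ are contractible. Let $\cV^\circ$ be the open substack where either $M$ is injective, or $M$ has corank one and $q\ne0$.

\begin{lem}\label{glue}
The complement of the triple locus in $\cX$ is isomorphic to $\cV^\circ$. Translation of $q$ by $\Sym^2B(-d)$ extends to a morphism over $H$ from a neighbourhood of the zero section of $\cX\times_P\Sym^2B(-d)$ to $\cX$, which is the identity on the zero section.
\end{lem}
\begin{proof}
It suffices to compare regular points. Where $M$ is injective, both sides describe a hypersurface $f=0$. Where $M$ has corank one, $I$ is locally generated by a regular sequence $x,y$, and $S_M=I^2(d)$. If $q\neq0$, we may arrange $f=x^2+bxy+b'y^2$ up to a unit. The corresponding algebra is the complete intersection
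$$\cO[t]/(t^2+bt+b',\,x-yt).$$
Conversely, near a fibre of length two, $\cO_F$ is generated by one element $t$. Its ideal has two generators, one of which can be taken to be a monic quadratic polynomial. So $\cO_F$ has the form above.

Translation changes $\alpha$ by a column with entries in $I$, so it preserves the rank condition. Over a chart, it thus produces a flat deformation of a non-singular total space. This is non-singular near the zero section, and defines the required morphism.
\end{proof}

\begin{dfn}
Let $\cX^+$ be the smooth, non-separated stack obtained by gluing $\cX$ and $\cV$ along $\cV^\circ$. The triple locus is the complement of $\cV$ in $\cX^+$. Let $\cU$ be the stack of $N$-jets of sections of $\cX^+$ that lie either in $\tJ$ or in the stack $\cU^0$ of jets of sections of $\cV$.

We denote by $\cS$ the stack of sections $P\to\cX^+$ such that all jets lie in $\cU$, the matrix $M$ drops rank on a curve and has corank $\ge2$ at only finitely many points, and the preimage of the triple locus has length $T$.
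\end{dfn}

We keep calling this preimage the triple scheme. It may omit some points at which $M$ has corank $\ge2$. The space $\tM$ is the open subset of $\cS$ where all jets lie in $\tJ$.

\begin{lem}
$\cS$ is an algebraic space, locally of finite type.
\end{lem}
\begin{proof}
Sections in $\cS$ have no automorphisms: they are regular near the triple scheme, and $S_M$ is a sheaf by the acyclicity lemma. For an open subfunctor of the sections of a stack over $P$, all hypotheses of the Artin--Lurie criterion \cite[Thm.~18.3.0.1]{Lur} are formal, except for effectivity.

So consider compatible sections over the Artinian quotients of a complete local Noetherian ring $R$. The matrix $M$ and the form $f$ are defined over $R$, and satisfy the rank condition by Krull's intersection theorem. The locus where $M$ has corank $\ge2$ is finite over $R$. It is a disjoint union $W\sqcup W'$, where $W$ specializes to the triple scheme. The pair $(M,f)$ defines a unique section of $\cX$ near $W$, and a unique section of $\cV$ off $W\sqcup W'$. Near $W'$ we have $f\in I^2(d)$, again by Krull's theorem. There the kernel of $S_M\to I^2(d)$ is finite over $R$, hence complete. So the given formal lift of $f$ to $S_M$ is algebraic, in a unique way.
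\end{proof}

For a germ of a matrix $M$, let $T^1(M)$ be the module of all matrices modulo the submodule generated by the partial derivatives of $M$ and by its products with square matrices on either side.

\begin{dfn}
Fix an integer $c$ and take $N=2c+1$. A jet in $\cU$ over the triple locus is \emph{good} if $\dim T^1(M)$ and the colength of $\Fit_2$ are both at most $c$. This colength is its \emph{weight}. All jets in $\cU^0$ are good, of weight $0$.
\end{dfn}

By Nakayama's lemma, these are open conditions on the jet. In a chart, every jet has an extension that is transversal, away from $p$, to the loci where $M$ has corank $1$ and corank $\ge2$. For such a germ both numbers are finite. By Remark~\ref{tougeron}, we can therefore fix $c=c(k,r)$ so that \emph{the jets which are not good have codimension at least $n+4$}, and so that ordinary triple points are good.

\begin{lem}\label{vanish}
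Let $M$ be as in the definition of $\cS$, and let $\fb$ be an ideal of colength $\le e$. Let $\cK$ be a bounded coherent complex on $P$ in degrees $\le0$. Suppose there is a map $\fb\Sym^2B(-d)\to\cK$ which, off a finite set, is isomorphic to the projection onto $S_M$. Then $H^i(P;\cK)=0$ for $i>0$.
\end{lem}
\begin{proof}
The summands of $\Sym^2B(-d)$ have degree $\ge2e$, so the source of the map has no higher cohomology. The cone lies in degrees $\le0$. Its cohomology sheaves have finite support, except for the one in degree $-1$. That one agrees off a finite set with the cokernel of the injection $\Lambda^2A(-d)\to A\otimes B(-d)$. These two bundles are sums of line bundles of non-negative degree. So $H^2$ and $H^3$ vanish for the cokernel, and hence for every coherent sheaf that agrees with it off a finite set.
\end{proof}

The next two lemmas play the role of the vector bundle lemma in \cite[\S2]{Tom}. Their proofs determine $e_0(k,r,T)$.

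\begin{lem}\label{smooth}
For distinct points $p_1,\dots,p_s$ with $0\le s\le2T$, the jet map $\cS\to\prod\cU_{p_i}$ is smooth. In particular $\cS$ is smooth.
\end{lem}
\begin{proof}
Let $\fa=\prod\m_{p_i}^{N+1}$. Pull back tangent complexes along a section in $\cS$ and take the derived tensor product with $\fa$. This gives a triangle
$$\cK\to\cK'\to\fa\,\cH om(A,B),\qquad\cK=\fa\otimes T_{\cX^+/H},\quad\cK'=\fa\otimes T_{\cX^+/P}.$$
The relative tangent complex of the jet map is $R\Gamma(\cK')$, so we must show $H^i(\cK')=0$ for $i>0$.

The complex $\cK'$ lies in degrees $\le0$. It is thus an extension of the kernel of
$$\fa\,\cH om(A,B)\to\cH^1(\cK)$$
by $\tau_{\le0}\cK$. The sheaf $\cH^1(T_{\cX^+/H})$ is supported on the triple locus, so it is killed by $\Fit_2^b$ for some $b=b(r)$. Hence the kernel contains $\fa\Fit_2^b\cH om(A,B)$, with finite colength. The ideal $\fa\Fit_2^b$ has bounded colength, and the summands of $\cH om(A,B)$ have degree $\ge e$. So the kernel has no higher cohomology if $e_0$ is large.

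The derivative of the translation in Lemma~\ref{glue} gives a map $\fa\Sym^2B(-d)\to\tau_{\le0}\cK$, to which Lemma~\ref{vanish} applies.
\end{proof}

For a collection $\xi$ of good jets at distinct points, let $\cS(\xi)$ be the fibre of the jet map over $\xi$, and let $w(\xi)$ be the sum of the weights.

\begin{lem}\label{fibre}
If $\xi$ consists of at most $2T$ good jets and $w(\xi)=T$, then $\cS(\xi)$ is $n$-connected.
\end{lem}
\begin{proof}
Call a point special if $\xi$ prescribes a jet of positive weight there. These points support the whole triple scheme. Let $\cG$ be the sheaf of formal germs at the special points with the prescribed jets, and let $\Lambda$ be the automorphism group of these jets. By Lemma~\ref{contract}, $\cG$ is contractible. So it suffices to show that the restriction $\cS(\xi)/\Lambda\to\cG/\Lambda$ is $(n+1)$-connected. Germs in $\cG/\Lambda$ are regular, so they are given by pairs $(M,f)$. The element $f$ lies in the saturation $I^{(2)}$ of $I^2$ with respect to $\m$.

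We need two local facts. Consider the group of formal changes of coordinates and of bases of $A$ and $B$. Since $\m^cT^1(M)=0$, successive approximation gives the first one, also in families:
\begin{enumerate}
\item[(i)] If $M'\equiv M\bmod\m^{c+l}$ and $l\ge c+2$, then $M'=gM$ for a group element $g\equiv1\bmod\m^l$.
\item[(ii)] There is $N'>N$, depending only on $c$ and $r$, such that $I^{(2)}\cap\m^{N'}\subset\m^{N+1}I^2$.
\end{enumerate}
For a single matrix, (ii) is the Artin--Rees lemma. By (i), $M$ is equivalent to its Taylor polynomial of degree $N$. These polynomials form a family of finite type, so $N'$ is uniform by generic flatness and Noetherian induction. We also see that $M$ is locally constant up to equivalence in any family in $\cG/\Lambda$.

Call $(M',f')$ \emph{close} to $(M,f)$ if $M'\equiv M\bmod\m^{c+N'}$ and $f'\equiv f\bmod\m^{N'}$. Fix $(M,f)\in\cG/\Lambda$ and any such $M'$, and choose $g$ as in (i). Then the germs in $\cG/\Lambda$ that have matrix $M'$ and are close to $(M,f)$ form exactly the coset
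\begin{equation}\label{coset}
gf+\bigl(I'^{(2)}\cap\m^{N'}\bigr).
\end{equation}
Indeed, they all lie in it. Conversely, by (ii) every element of the coset is a translate of $gf$ by $\m^{N+1}\Sym^2B(-d)$. By Lemma~\ref{glue} it is a germ with the same $N$-jet.

Let $\cR$ be the sheaf of pairs consisting of a section in $\cS(\xi)/\Lambda$ and a germ in $\cG/\Lambda$ close to it. By \eqref{coset}, the projection $\cR\to\cS(\xi)/\Lambda$ is a composition of two torsors under sheaves of vector spaces. So it is a homotopy equivalence, and restriction defines a section of it. It remains to prove that $\cR\to\cG/\Lambda$ is $(n+1)$-connected.

Over a given germ, we first choose the global matrix. It ranges over an affine space, defined by jets of bounded order at the points of $\xi$. We must exclude the matrices that drop rank on a surface or have corank $\ge2$ on a curve. The former drop rank somewhere on each of $n+2$ general lines. The latter have corank $\ge2$ at $n+2$ points away from those of $\xi$, and each of these costs $6-3$ conditions. For large $e_0$ the conditions are independent, so both loci have codimension $\ge n+2$.

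Next we choose $q$. It ranges over a torsor under the linear stack of $R\Gamma(\cK)$. Here $\cK$ is $I^{(2)}\cap\m^{N'}$ near a special point, the derived tensor product $\m^{N+1}\otimes S_M$ near the other points of $\xi$, and $S_M$ elsewhere. By Lemma~\ref{vanish}, $R\Gamma(\cK)$ lies in degrees $\le0$. This second step is therefore a torsor under a vector bundle stack, hence a homotopy equivalence.
\end{proof}

\section{Simplicial resolutions}\label{simplicial}

We need a truncated Vassiliev resolution that applies both to stacks and to spaces of continuous sections. Put $\nu=n+2$, and let $K$ be the compact space of probability measures on $P$ with at most $\nu$ atoms. The stratum of measures with exactly $s$ atoms has real dimension $7s-1$.

\begin{dfn}
Let $Y$ be a space and $D\subset Y\times P$ a closed subset. For $\mu\in K$, consider the open subsets
$$Y'=\{y\mid D_y=\emptyset\},\qquad Y^\mu=\{y\mid\operatorname{supp}\mu\not\subset D_y\}.$$
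Let $\cC$ be the complex of sheaves on $K$ that has, for each singular simplex of $Y$, a constant summand on the closed set of those $\mu$ for which the simplex is not contained in $Y^\mu$. Its stalk at $\mu$ is $C_\bullet(Y,Y^\mu)$. We write $R(Y,D)=R\Gamma(K;\cC)$.
\end{dfn}

There is a natural map
\begin{equation}\label{resolution}
C_\bullet(Y,Y')\to R(Y,D).
\end{equation}
Since $K$ is compact and finite-dimensional, both sides commute with homotopy colimits in $Y$. For a stack we use the realization of a simplicial atlas.

\begin{lem}\label{converge}
The map \eqref{resolution} is $\nu$-acyclic in each of the following cases.
\begin{enumerate}
\item[(i)] $Y$ is an oriented semialgebraic manifold and $D$ is semialgebraic, or $Y$ is a smooth stack and $D$ is algebraic. Moreover, the space of $y\in Y$ together with $\nu+1$ distinct points of $D_y$ has real dimension at most $\dim_\R Y-2(\nu+1)$.
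\item[(ii)] $Y$ is the space of sections of a fibration $E$ over the complement of a finite set $Q\subset P$, and $D$ is the set where a section leaves an open subfibration $E'$. The pair $(E,E')$ is fibrewise $7$-connected, and near $Q$ the sections are required to equal a fixed section of $E'$.
\end{enumerate}
\end{lem}

Case (ii) is a relative form of the convergence of the spectral sequences for mapping spaces of Anderson \cite{And} and Vassiliev \cite{Vas}; compare also \cite{Aum3}.

\begin{proof}
(i) We may assume that $Y$ is a manifold, of real dimension $m$. Put
$$\widetilde D=\{(y,\mu)\mid\operatorname{supp}\mu\subset D_y\}.$$
By Poincar\'e duality, \eqref{resolution} is the pullback $H_c^{m-\bullet}(Y\setminus Y')\to H_c^{m-\bullet}(\widetilde D)$. Let $Y_1$ be the closure of the set where $D_y$ has more than $\nu$ points. Away from $Y_1$, the projection $\widetilde D\to Y\setminus Y'$ is proper and its fibres are simplices. By hypothesis $Y_1$ has dimension $\le m-2\nu-2$, and its preimage has dimension $\le(m-2\nu-2)+(\nu-1)$. So neither contributes in homological degree $\le\nu+2$.

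(ii) Write $\Phi(Y,D)$ for the cone of \eqref{resolution}. It is homotopy invariant, and functorial for maps $(Y_1,D_1)\to(Y,D)$ such that $D_1$ contains the preimage of $D$. We show that every homology class of $\Phi(Y,D)$ comes from a pair as in (i).

By compactness, the class comes from $(Y_1,D_1)$, where $Y_1$ is a compact polyhedron and $D_1$ is a polyhedral neighbourhood of the preimage of $D$, disjoint from $Y_1\times Q$. After thickening, we may assume that $Y_1$ is a compact polyhedral domain in some $\R^m$ and that the class comes from a relatively compact semialgebraic open subset $Y_0$ of its interior.

Triangulate $Y_1\times P$ so that the closure $C$ of the complement of $D_1$ is a subcomplex. Let $D_2\subset D_1$ be the polyhedron dual to the union of $C$ and the $7$-skeleton. It has real codimension $\ge8$, and its complement retracts onto that union. As $(E,E')$ is $7$-connected, we can deform the sections, relative to $C$, until they map the complement of $D_2$ into $E'$. So the class comes from $(Y_0,D_2)$.

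Let $V$ be a small ball in a finite-dimensional space of real polynomial maps $\beta\colon P\to\R^m$ that interpolates arbitrary values at any $\nu+1$ points. Denote by $\gamma_y$ the section attached to $y\in Y_1$. Extend the family to $Y_0\times V$ by $\gamma_{y,\beta}(p)=\gamma_{y+\beta(p)}(p)$, and take as closed subset the preimage of $D_2$ under $(y,\beta,p)\mapsto(y+\beta(p),p)$. For $\nu+1$ distinct points the corresponding map to $(Y_1\times P)^{\nu+1}$ is a submersion. So this pair satisfies (i).
\end{proof}

\section{Proof of Lemma~\ref{main}}\label{proof}

Let $\sigma\subset\cU$ be the stack of jets of ordinary triple points, that is, of three immersed sheets meeting transversally. It is a bundle over $P$ with connected fibres. The derivative of a jet in $\sigma$ identifies $T_P$ with the normal bundle of $\sigma$. Put $\cU^\ord=\cU^0\cup\sigma$.

Both $\cU^\ord$ and $\tJ$ are open in $\cU$, with complements of codimension $\ge4$ in each fibre over $P$. This follows from Lemma~\ref{stack} and from the fact that $\cV\setminus\cV^\circ$ has codimension $5$.

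The fibres of $\cU^0\to P$ are contractible. This gives $\cU$ a preferred section up to homotopy, and identifies $\cU^\ord$ with the fibrewise Thom space of $T_P$ over $\sigma$. The class of the triple locus in $H^6(\cU,\cU^0)$ assigns a degree to every compactly supported section. We use the following theorem of McDuff, in its version with labels.

\begin{prop}[\cite{McD}, \cite{CP}]\label{mcduff}
Let $Q\subset P$ be finite and let $\sigma\to P\setminus Q$ be a fibre bundle with path-connected fibres. Let $C_m(P\setminus Q;\sigma)$ be the space of $m$ unordered distinct points with labels in $\sigma$. The Pontryagin--Thom collapse maps it to the space of compactly supported sections of degree $m$ of the fibrewise Thom space of $T_P$ over $\sigma$. This map is a homology isomorphism in a range that tends to infinity with $m$.
\end{prop}

Choose $T_0\ge(n+3)\nu$ such that this map is $n$-acyclic whenever $|Q|\le(n+2)\nu$ and $m\ge T_0-c(n+2)\nu$. In what follows, $\xi$ is a collection of at most $(n+2)\nu$ good jets, and $Q$ is the set of points at which they are prescribed.

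Let $\Gamma(\xi)$ be the space of compactly supported sections of $\cU$ over $P\setminus Q$ of degree $T-w(\xi)$. In a family in $\cS(\xi)$, the ideal $\Fit_2$ contains $\m^c$ at each point of $Q$, by Nakayama's lemma. So no other point of the triple scheme can approach $Q$, and the jets on a punctured neighbourhood of $Q$ lie in $\cU^0$. Taking jets therefore defines a map
$$\alpha_\xi\colon\cS(\xi)\to\Gamma(\xi).$$

Let $\Sigma$ be $\cU\setminus\cU^\ord$; if $Q$ is empty, we also allow $\Sigma=\cU\setminus\tJ$. A prime will denote the open subset of sections that avoid $\Sigma$ over $P\setminus Q$.

\begin{lem}\label{step}
Let $-1\le i\le n$ and $|Q|\le(n+1)\nu$. Suppose that $\alpha_{\xi\cup\eta}$ is $i$-acyclic whenever $\eta$ consists of between $1$ and $\nu$ good jets at further points. Then the map of pairs
$$(\cS(\xi),\cS(\xi)')\to(\Gamma(\xi),\Gamma(\xi)')$$
is $(i+1)$-acyclic.
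\end{lem}
\begin{proof}
Using an open mapping cylinder, represent $(\cU,\cU\setminus\Sigma)$ by a pair $(E,E')$ as in Lemma~\ref{converge}(ii). For $\cS(\xi)$, let $D$ be the set of pairs of a section and a point outside $Q$ at which its jet lies in $\Sigma$. We have just seen that $D$ is closed. By Lemma~\ref{smooth}, each point of $D_y$ costs at least $4-3$ complex conditions, so Lemma~\ref{converge}(i) applies. It is thus enough to prove that the map between the two complexes $R$ is $(i+1)$-acyclic.

The stratum of $K$ with $s$ atoms has dimension $7s-1$. So it suffices to show that the map on stalks at a measure with atoms $p_1,\dots,p_s$ is $(i+7s)$-acyclic. If an atom lies in $Q$, both stalks vanish. Otherwise we apply Lemma~\ref{fibrewise} to the smooth map $\cS(\xi)\to\prod\cU_{p_j}$, the evaluation fibration of $\Gamma(\xi)$, and the closed substack $\prod\Sigma_{p_j}$.

We first identify the map on fibres over good jets $\eta$. On small balls around the $p_j$, the jet map of $\cS(\xi\cup\eta)$ factors through the sheaf of holomorphic germs with jets $\eta$. These germs lie in $\cV$ away from the centres, and the sheaf is contractible by Lemma~\ref{contract}. Hence the map on fibres is homotopic to $\alpha_{\xi\cup\eta}$, followed by gluing in fixed sections on the balls. The gluing map is a homotopy equivalence onto the fibre of evaluation, because a ball retracts to its centre. So the map on fibres is $i$-acyclic.

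Now $\prod\Sigma_{p_j}$ has codimension $\ge4s$. The part where some jet is not good has codimension $\ge n+4+4(s-1)$. By Lemma~\ref{fibrewise}, the map on stalks is $\min(i+8s,\,2n+8s-1)$-acyclic, and this number is at least $i+7s$.
\end{proof}

\emph{Ordinary triple points.} Take $\Sigma=\cU\setminus\cU^\ord$. A section in $\cS(\xi)'$ has $T-w(\xi)$ triple points outside $Q$, all of them ordinary. Recording their jets gives a map
$$\cS(\xi)'\to C_{T-w(\xi)}(P\setminus Q;\sigma).$$
It is smooth by Lemma~\ref{smooth}, and its fibres are $n$-connected by Lemma~\ref{fibre}. By Lemma~\ref{fibrewise} it is $n$-acyclic. The jet of each section is transversal to $\sigma$ and induces the tautological identification of $T_P$ with the normal bundle. Hence the restriction of $\alpha_\xi$ to $\cS(\xi)'$ is this map followed by the Pontryagin--Thom collapse. By Proposition~\ref{mcduff}, $\cS(\xi)'\to\Gamma(\xi)'$ is $n$-acyclic.

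\emph{Adding the collisions.} We show by induction on $i=-1,0,\dots,n$ that $\alpha_\xi$ is $i$-acyclic whenever $|Q|\le(n+1-i)\nu$. For $i=-1$ there is nothing to prove. Suppose the claim holds for some $i<n$, and let $|Q|\le(n-i)\nu$. By Lemma~\ref{step} the map of pairs is $(i+1)$-acyclic. By the previous paragraph, so is the map of open subsets. The long exact sequence shows that $\alpha_\xi$ is $(i+1)$-acyclic. In the end, $\alpha_\xi$ is $n$-acyclic for $|Q|\le\nu$.

\emph{Removing the singular surfaces.} Now take $Q=\emptyset$ and $\Sigma=\cU\setminus\tJ$. Then $\cS'=\tM$, which is smooth by Lemma~\ref{smooth}, and $\Gamma(\emptyset)'$ is the degree $T$ part of $\Gamma(\tJ)$. Lemma~\ref{step} with $i=n$ shows that the map of pairs is $(n+1)$-acyclic. Since $\alpha_\emptyset$ is $n$-acyclic, so is $\tM\to\Gamma(\emptyset)'$.

Finally, the inclusions of $\cU^\ord$ and $\tJ$ in $\cU$ are fibrewise $7$-connected, so they induce bijections on the components of the spaces of sections. The degree $T$ part of $\Gamma(\cU^\ord)$ is connected by Proposition~\ref{mcduff}. Hence $\Gamma(\emptyset)'$ is a single component of $\Gamma(\tJ)$. As $n=k+1$, this proves Lemma~\ref{main}. \qed

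\end{document}
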